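\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\bA}{\mathbb A}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gq}{\mathfrak q}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Av}{\on{Av}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\ord}{\on{ord}}
\newcommand{\Nm}{\on{Nm}}
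\newcommand{\PGL}{\on{PGL}}
\newcommand{\SL}{\on{SL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\QED}{$\square$}

\begin{document}
\title[Rational points and unipotent equivariance]{Rational points on compactifications of unipotent groups and on spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth projective variety over a number field. We prove the Manin--Peyre conjecture, together with adelic equidistribution, whenever a unipotent group has a dense orbit on $Y$. We prove it also for a large class of spherical varieties of split reductive groups, which contains all the toroidal ones with connected generic stabilizer in a Borel subgroup. If a split solvable group has a dense orbit on $Y$ with connected stabilizers, we obtain the predicted order of magnitude.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

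\sssec{} The aim of this paper is to count rational points of bounded height on varieties with a dense orbit of a solvable group. Only a one-sided action of the group is assumed.

\sssec{} Let $F$ be a number field with ring of adeles $\bA$. Let $Y$ be a smooth projective geometrically integral variety of positive dimension over $F$, and $\rho$ the rank of $\Pic Y$. All the varieties on which we count points will be $F$-rational, so the Brauer group plays no role. An adelic metric on $-K_Y$ gives a height $H$ on $Y(F)$ and Peyre's Tamagawa measure $\tau$ on $Y(\bA)$, recalled in Section~\ref{Sect_tau}.

Set $N=\Hom(\Pic Y,\RR)$. Let $dn$ be the Lebesgue measure normalized by the lattice dual to $\Pic Y$, let $N^+\subset N$ be the dual of the effective cone, and put
$$
\kappa(n)=\la -K_Y,n\ra,\qquad \alpha(Y)=\frac{1}{(\rho-1)!}\int_{N^+}e^{-\kappa(n)}dn .
$$
We say that the \emph{Manin--Peyre conjecture holds} on an open subset $Y^\circ\subset Y$ if, for every adelic metric and every continuous function $\varphi$ on $Y(\bA)$,
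\begin{equation}
\label{MP}
\lim_{X\to\infty}\frac{1}{X(\log X)^{\rho-1}}\sum_{y\in Y^\circ(F),\; H(y)\le X}\varphi(y)=\alpha(Y)\int_{Y(\bA)}\varphi\,d\tau .
\end{equation}
For $\varphi=1$ this is the asymptotic formula predicted in \cite{FMT}, \cite{Pe1}.

\sssec{} The asymptotic formula is known for flag varieties \cite{FMT}, toric varieties \cite{BT}, toric bundles over flag varieties \cite{StT}, wonderful compactifications of semisimple groups \cite{STT}, \cite{GMO}, and certain homogeneous spaces with semisimple stabilizer \cite{GO}.

For unipotent groups, Chambert-Loir and Tschinkel \cite{CLT} settled the commutative case. Shalika and Tschinkel \cite{ST} treated the compactifications to which \emph{both} the left and the right translations extend. With a one-sided action the height is invariant under a compact open subgroup on one side only, and this obstructs the spectral method. The closest results we know in that situation concern the two-dimensional group $ax+b$. They are due to Tanimoto and Tschinkel \cite{TT} and to Wang \cite{Wa}. For spherical varieties of semisimple rank one, a series of cases over $\QQ$ was established by Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG}. To our knowledge, the general unipotent and spherical cases have remained open.

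\sssec{Main results} Our first result settles the unipotent case.

\begin{Thm}
\label{Thm_unip}
Assume that a unipotent group over $F$ acts on $Y$ with a dense orbit $Y^\circ$. Then the Manin--Peyre conjecture holds on $Y^\circ$.
\end{Thm}

Nothing is assumed about the singularities of $Y-Y^\circ$ or the fields of definition of its components. The theorem applies to all smooth projective one-sided equivariant compactifications of unipotent groups, for example to Bott--Samelson varieties.

Let now $G$ be a split connected reductive group with a Borel subgroup $B_G$, and let $Y$ be a spherical $G$-variety with dense $B_G$-orbit $Y^\circ$. For a set $J$ of simple roots write $P_J$ for the corresponding standard parabolic. A simple root $\alpha$ is \emph{of type T} if it is a spherical root of $Y$. In this case there is a rational $B_G$-eigenfunction $\chi_\alpha$ on $Y$ of weight $\alpha$. Consider the following condition.
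\begin{itemize}
\item[$(*)$] Let $J$ be a nonempty union of connected components of the Dynkin diagram of $G$, consisting of roots of type T. Then for some $\alpha\in J$ the divisor of $\chi_\alpha$ has a $P_J$-stable geometric component.
\end{itemize}
It is vacuous unless all the simple roots of some simple factor of $G$ are of type T. It also holds if $Y$ is toroidal, in particular wonderful, or if $G$ has semisimple rank one (Lemma~\ref{Lm_divisors}).

\begin{Thm}
\label{Thm_sph}
Assume that the stabilizers in $B_G$ of the points of $Y^\circ$ are connected, and that $(*)$ holds. Then the Manin--Peyre conjecture holds on $Y^\circ$.
\end{Thm}

The connectedness assumption cannot be dropped. The Hilbert scheme of two points on $\PP^2$ is spherical, and Le Rudulier \cite{LR} showed that a dense thin set has to be removed from it.

\sssec{Other results} In both cases we prove a finer statement, in which the heights for all line bundles are prescribed up to bounded factors, in the spirit of \cite{Pe2}. The order of magnitude is obtained in greater generality, in particular without $(*)$.

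\begin{Thm}
\label{Thm_solv}
Assume that a split connected solvable group acts on $Y$ with a dense orbit $Y^\circ$, whose points have connected stabilizers. Then for large $X$
$$
\#\{y\in Y^\circ(F)\mid H(y)\le X\}\asymp X(\log X)^{\rho-1}.
$$
\end{Thm}

\sssec{Local and global objects} Our use of factorization was suggested by the paper of Dhillon and Lysenko \cite{DL} on sheaves. They compare a global object, the intersection cohomology sheaf of Drinfeld's compactification, with a factorizable local object spread over all finite subsets of a curve. The comparison takes place among objects equivariant under the loop group of a unipotent group. On the global side this equivariance is tested by modifications at auxiliary points of the curve.

Our argument over number fields resembles this scheme; no theorem of \cite{DL} is used. Let $U$ be the unipotent radical of our solvable group. Factorization becomes an Euler product, which computes the average of the counting measure over $U(\bA)/U(F)$ (Section~\ref{Sect_loc_glob}). It then remains to prove that any limit of the counting measures is invariant under $U(\bA)$. We test this by modifying a point at one large auxiliary prime, at which it meets the boundary (Sections~\ref{Sect_equiv} and \ref{Sect_sph}).

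Several other ideas should be acknowledged. Factorization for maps to varieties with a dense solvable orbit appears in \cite{BHM} and \cite{SW}. The Euler product of Section~\ref{Sect_loc_glob} is of the kind used in \cite{BT} and \cite{CLT}. The induction along a central series is Furstenberg's argument for skew products \cite{Fu}. Our use of $\sum_v q_v^{-1}=\infty$ is close to Neshveyev's proof of ergodicity for the Bost--Connes system \cite{Ne} and to the dual Tur\'an--Kubilius inequality \cite{El}. The last step in the spherical case is the equidistribution of Hecke points \cite{COU}, \cite{GMO}.

\begin{Rem}
The method gives no error term, and we consider only the anticanonical height and split tori. Several of the papers quoted above are stronger in these respects. We do not prove (\ref{MP}) in the full generality of Theorem~\ref{Thm_solv}, see Remark~\ref{Rem_example}.
\end{Rem}

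\ssec{Conventions}

\sssec{} For a finite place $v$ write $\cO_v$ for the ring of integers of $F_v$, $\varpi_v$ for a uniformizer and $q_v$ for the order of the residue field. The Haar measures on the fields $F_v$ give volume one to $\bA/F$ and to almost all $\cO_v$. We fix a nontrivial character $\psi=\prod\psi_v$ of $\bA/F$.

The letter $S$ denotes a finite set of places containing the archimedean ones, and $F_S=\prod_{v\in S}F_v$. It is always so large that the varieties, morphisms and metrics under discussion come from models over the ring of $S$-integers, with the same smoothness and incidence properties.

\sssec{} Measures are Radon measures, and their convergence is tested on continuous functions with compact support. For a linear algebraic group $V$ set $[V]=V(\bA)/V(F)$. If $V$ is unipotent, $[V]$ is compact and we give it the invariant probability measure. If moreover $V(\bA)$ acts on a locally compact space and $\mu$ is a $V(F)$-invariant measure on it, we put
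$$
\Av^V\mu=\int_{[V]}u\mu\,du .
$$
The operation $\Av^V$ commutes with limits of sequences.

\section{Limit measures}
\label{Sect_limit}

In this section we introduce the counting measures and reduce (\ref{MP}) to their convergence.

\ssec{Basic geometric objects}

\sssec{} Let a split connected solvable group with unipotent radical $U$ act on $Y$ as in Theorem~\ref{Thm_solv}. A homogeneous space of such a group has a rational point, so pick $y_0\in Y^\circ(F)$. The image of its stabilizer in the quotient by $U$ is a subtorus. Choose a complementary subtorus $T$ inside a maximal torus, and set $B=U\rtimes T$, $d=\dim T$. Then $B$ is transitive on $Y^\circ$, and the stabilizer $U_0$ of $y_0$ in $B$ is contained in $U$.

Let $\gq:Y^\circ=B/U_0\to T$ be the projection. Its fibres are the $U$-orbits, and $Y^\circ$ is the product of $T$ with an affine space. So $Y$ is rational, and $Y-Y^\circ$ is a divisor. Write $D_i$, $i\in I$, for its irreducible components over $F$, and $F_i$ for the algebraic closure of $F$ in $F(D_i)$. Define $n_i\in X_*(T)$ by
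$$
\ord_{D_i}(\chi\circ\gq)=\la\chi,n_i\ra,\qquad\chi\in X^*(T).
$$

\begin{Lm}
\label{Lm_Pic}
i) There is an exact sequence of lattices $0\to X^*(T)\to\ZZ^I\to\Pic Y\to0$. The homomorphism
$$
\prod_i\on{Res}_{F_i/F}\Gm\to T,\qquad(x_i)\mapsto\prod_i n_i(\Nm_{F_i/F}x_i),
$$
has a section over $F$.

\smallskip\noindent
ii) The $D_i$ generate the effective cone, and $-K_Y\sim\sum a_iD_i$ with all $a_i\ge1$.
\end{Lm}
\begin{proof}
i) Over $F$ and over $\bar F$, the variety $Y^\circ$ has trivial Picard group, and its units modulo constants form $X^*(T)$. This gives the sequence and its analog over $\bar F$. Since $Y$ is $F$-rational, $\Pic Y_{\bar F}$ is a direct summand of a permutation Galois module (\cite{CTS}, Appendix~2.A). Any extension of a permutation module by $\ZZ$ splits, by Shapiro's lemma. So the sequence over $\bar F$ splits equivariantly, and we pass to the dual tori.

\smallskip\noindent
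ii) A power of any line bundle is $B$-linearizable, and any nonzero representation of $B$ contains an eigenvector. This gives the first claim. The image of $\wedge^{\dim Y}\on{Lie}B$ in $H^0(Y,-K_Y)$ is a nonzero subrepresentation, consisting of sections which vanish on $Y-Y^\circ$. Take the divisor of an eigenvector in it.
\end{proof}

\ssec{The space $\cZ$}

\sssec{} Let $G\supset B$ be a connected linear algebraic group acting on $Y$. One may take $G=B$ until Section~\ref{Sect_sph}. Choose $G$-linearized line bundles $L_1,\ldots,L_\rho$ with adelic metrics, forming a basis of $\Pic Y\otimes\QQ$. We take $L_1=-K_Y$ with its natural linearization and the given metric. Define $c_v:G(F_v)\times Y(F_v)\to N$ by
$$
\la L_k,c_v(g,y)\ra=\log\|l\|_v-\log\|gl\|_v,
$$
where $l$ is a nonzero vector in the fibre of $L_k$ at $y$. This is a continuous cocycle. For $v\notin S$ it vanishes on $G(\cO_v)\times Y(F_v)$. So $G(\bA)$ acts continuously on the locally compact space
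$$
\cZ=Y(\bA)\times N,\qquad g(y,n)=\Big(gy,\;n+\sum_vc_v(g_v,y_v)\Big).
$$

\sssec{} Since $U_0$ is unipotent, $L_k$ has a nowhere vanishing $B$-invariant section $s_k$ on $Y^\circ$. Define $h_v:Y^\circ(F_v)\to N$ by $\la L_k,h_v(y)\ra=-\log\|s_k(y)\|_v$, and set $h=\sum_vh_v$ on $Y^\circ(\bA)$. One has
\begin{equation}
\label{cocycle}
h_v(by)=h_v(y)+c_v(b,y),\qquad b\in B(F_v).
\end{equation}
On rational points $h$ is the system of logarithmic heights. In particular, $H=e^{\kappa\circ h}$, and each $\la D_i,h\ra$ is bounded below on $Y^\circ(F)$. By the product formula $h$ extends to $Y(F)$, and $g(y,h(y))=(gy,h(gy))$ for $g\in G(F)$, $y\in Y(F)$.

\sssec{}
\label{Sect_tau}
Let $\omega=s_1^{-1}$, an invariant volume form on $Y^\circ$. The local Tamagawa measure on $Y(F_v)$ is $\tau_v=e^{-\kappa\circ h_v}|\omega|_v$. For $v\notin S$ it is the canonical measure, which gives mass $q_v^{-\dim Y}$ to each residue class. Let $\lambda$ and $\lambda_i$ be the residues at $1$ of the zeta functions of $F$ and $F_i$ with the factors above $S$ removed. Write $\zeta_v$ and $\zeta_{i,v}$ for the values at $1$ of their factors above $v$. The $L$-function of $\Pic Y_{\bar F}$ is $\zeta_F^{-d}\prod_i\zeta_{F_i}$, so Peyre's measure is
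\begin{equation}
\label{tau}
\tau=\lambda^{-d}\prod_i\lambda_i\cdot\prod_{v\in S}\tau_v\cdot\prod_{v\notin S}\Big(\zeta_v^d\prod_i\zeta_{i,v}^{-1}\Big)\tau_v .
\end{equation}
The Jacobian of $g\in G(F_v)$ at $y$ with respect to $\tau_v$ is $e^{-\kappa(c_v(g,y))}$. Hence the measure
$$
m=\tau\otimes e^{\kappa(n)}dn
$$
on $\cZ$ is $G(\bA)$-invariant.

\ssec{Counting measures}

\sssec{} For $\eta\in N$ consider the $B(F)$-invariant measure on $\cZ$
$$
\mu_\eta=e^{-\kappa(\eta)}\sum_{y\in Y^\circ(F)}\delta_{(y,\,h(y)-\eta)} .
$$
Write $\eta\to\infty$ if $\la D_i,\eta\ra\to+\infty$ for all $i$. By a \emph{limit measure} we mean the limit of a convergent sequence $\mu_{\eta_k}$ with $\eta_k\to\infty$. The following is established in Section~\ref{Sect_loc_glob}.

\begin{Pp}
\label{Pp_average}
For a compact $C\subset\cZ$ the numbers $\mu_\eta(C)$, $\eta\in N$, are bounded. Every limit measure $\mu$ satisfies $\Av^U\mu=m$.
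\end{Pp}

\begin{Lm}
\label{Lm_reduction}
If every limit measure equals $m$, then (\ref{MP}) holds.
\end{Lm}
\begin{proof}
By the boundedness, $\mu_\eta\to m$ as $\eta\to\infty$. We may assume $\varphi\ge0$. Write $\Sigma(t)$ for the sum in (\ref{MP}) with $X=e^t$. Let $f\in C_c(N)$ be nonnegative of integral one, with $|\kappa|\le\epsilon$ on its support. Then
\begin{equation}
\label{sandwich}
\Sigma(t-\epsilon)\le\int_{\kappa(\eta)\le t}\mu_\eta(\varphi\otimes f)\,e^{\kappa(\eta)}d\eta\le\Sigma(t+\epsilon).
\end{equation}
The function $\eta\mapsto\mu_\eta(\varphi\otimes f)$ is bounded, and tends to $\tau(\varphi)\int fe^\kappa dn$ as $\eta\to\infty$. It vanishes unless $\min_i\la D_i,\eta\ra\ge-A$, for a constant $A$.

By Lemma~\ref{Lm_Pic} ii), the volume of $N^+\cap\{\kappa\le t\}$ for the measure $e^\kappa d\eta$ is asymptotic to $\alpha(Y)e^tt^{\rho-1}$. For any fixed $A'$, the region where $\kappa\le t$ and $-A\le\min_i\la D_i,\eta\ra\le A'$ has volume $o(e^tt^{\rho-1})$. Let $t\to\infty$ and then $\epsilon\to0$.
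\end{proof}

\sssec{Proof of Theorem~\ref{Thm_solv}} The upper bound follows from (\ref{sandwich}) and the boundedness. Let $\Omega\subset U(\bA)$ be a compact set surjecting onto $[U]$. Pick a compact $C\subset\cZ$ with $m(C)>0$, and pick $f$ such that $1\otimes f$ is positive on $\Omega^{-1}C$. Every limit measure satisfies $\mu(\Omega^{-1}C)\ge\Av^U\mu(C)=m(C)$. So $\liminf_{\eta\to\infty}\mu_\eta(1\otimes f)>0$, and (\ref{sandwich}) gives the lower bound. \QED

\section{Relation between local and global objects}
\label{Sect_loc_glob}

In this section we prove Proposition~\ref{Pp_average}. We write the unipotent average of $\mu_\eta$ as a convolution of local measures, and compare it with a sum over ideals.

\ssec{Factorization}

\sssec{} Let $dt$ be the Haar measure on $T(\bA)$ given by an invariant form, with the convergence factors $\zeta_v^d$ for $v\notin S$. Let $\xi\in C_c(T(\bA))$ be invariant under $K_T=\prod_{v\notin S}T(\cO_v)$. For a measure $\nu$ on $\cZ$ put $\xi*\nu=\int\xi(t)\,t\nu\,dt$.

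\begin{Pp}
\label{Pp_Euler}
Let $\varphi\in C(Y(F_S))$ and $f\in C_c(N)$. Then
$$
E(\eta)=(\xi*\Av^U\mu_\eta)(\varphi\otimes fe^{-\kappa})
$$
is bounded on $N$, and tends to $\tau(\varphi)\int\xi\,dt\int f\,dn$ as $\eta\to\infty$.
\end{Pp}
\begin{proof}
{\bf Step 1.} Set $C_T=T(\bA)/T(F)K_T$ and $\cG=C_T\times N$. Let $\Xi\in C_c(C_T)$ be the sum of the $T(F)$-translates of $\xi$.

For $\gamma\in T(F)$ the fibre $\gq^{-1}(\gamma)$ is a quotient of $U$ by a unipotent subgroup. So $U(F)$ and $U(\bA)$ are transitive on its rational and adelic points respectively. Unipotent groups have Tamagawa number one. Therefore averaging the sum over the rational points of the fibre over $[U]$ gives the integral over its adelic points (\cite{We}, Chapter~II). Under the isomorphism $T\times\gq^{-1}(\gamma)\to Y^\circ$ the form $\omega$ is a product of invariant forms defined over $F$. By the product formula, summing over $\gamma$ gives
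$$
E(\eta)=\int_{Y^\circ(\bA)}\Xi(\gq(y))\,f(h(y)-\eta)\,\varphi(y)\prod_{v\in S}d\tau_v\prod_{v\notin S}\zeta_v^d\,d\tau_v .
$$

The map $(\gq,h):Y^\circ(\bA)\to\cG$ is the product of the local maps $(\gq,h_v)$. Let $\nu_S$ be the direct image of $\varphi\prod_{v\in S}\tau_v$ in $\cG$. For $v\notin S$ let $\nu_v$ be that of $\zeta_v^d\tau_v$. Then $E(\eta)$ is the integral of $\Xi\otimes f(\cdot-\eta)$ against the convolution $\nu$ of $\nu_S$ and of all the $\nu_v$.

\medskip\noindent
{\bf Step 2.} Define $e_i\in N$ by $\la L_k,e_i\ra=\ord_{D_i}s_k$. For $v\notin S$ set
$$
g_{i,v}=(n_i(\varpi_v),\,e_i\log q_v)\in\cG .
$$
If $y\in Y^\circ(F_v)\subset Y(\cO_v)$ meets $D_i$ with multiplicity $k_i$, its image in $\cG$ is $\prod_ig_{i,v}^{k_i}$. The locus $Y^\circ(\cO_v)$, where all $k_i$ vanish, has mass one for $\zeta_v^d\tau_v$. The locus $\sum k_i\ge2$ has mass $O(q_v^{-2})$. Indeed, such a point either reduces to a singular point of $\cup D_i$, or meets the smooth part non-transversally. Let $d_{i,v}$ be the number of places of $F_i$ of degree one over $v$. By the Lang--Weil estimate,
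\begin{equation}
\label{nu_v}
\nu_v=\delta_1+\sum_i\frac{d_{i,v}}{q_v}\,\delta_{g_{i,v}}+O(q_v^{-3/2}),
\end{equation}
the error being measured in total variation.

\medskip\noindent
{\bf Step 3.} Let $C_i$ and $\sigma_i$ be the group and the measure attached to $F_i$ in Lemma~\ref{Lm_ideals}. Consider
$$
\Psi:\prod_iC_i\to\cG,\qquad(x_i)\mapsto\Big(\prod_in_i(\Nm x_i),\,-\sum_ie_i\log|x_i|\Big).
$$
Modulo maximal compact subgroups, this is the linear map $\RR^I\to(X_*(T)\otimes\RR)\times N$ sending the $i$-th basis vector to $(n_i,e_i)$. It sends $(\la D_i,\eta\ra)_i$ to $(0,\eta)$. By Lemma~\ref{Lm_Pic} i), it is a volume preserving isomorphism, and $\Psi$ is proper and surjective.

Let $\sigma=\Psi_*(\prod_i\sigma_i)$. By Tate's formula for the volume of the group of idele classes of norm one, $\Psi$ takes the product of the Haar measures of Lemma~\ref{Lm_ideals} to $\lambda^{-d}dt\,dn$. That lemma now gives two properties. First, the integrals against $\sigma$ of all the translates of $\Xi\otimes f$ are bounded. Second, for any fixed translate of $\Xi\otimes f(\cdot-\eta)$ the integral tends, as $\eta\to\infty$, to
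\begin{equation}
\label{main_term}
\lambda^{-d}\prod_i\lambda_i\cdot\int\xi\,dt\int f\,dn .
\end{equation}

\medskip\noindent
{\bf Step 4.} By unique factorization of ideals, $\sigma$ is a convolution of finite measures $\sigma_v$, $v\notin S$. The convolution inverse of $\sigma_v$ is the product of the measures $\delta_1-q_w^{-1}\delta_{\Psi(\varpi_w)}$ over all the places $w|v$ of all the $F_i$. So (\ref{nu_v}) gives
$$
\nu_v*\sigma_v^{-1}=\delta_1+O(q_v^{-3/2}).
$$
The convolution of these measures and of $\nu_S$ converges in total variation to a finite measure $\varepsilon$, and $\nu=\varepsilon*\sigma$. By Step~3 and dominated convergence, $E(\eta)$ is bounded and tends to the product of $\varepsilon(\cG)$ and (\ref{main_term}). Since $\sigma_v(\cG)=\prod_i\zeta_{i,v}$, our claim follows from (\ref{tau}).
\end{proof}

\sssec{Proof of Proposition~\ref{Pp_average}} Let $\Omega\subset U(\bA)$ be a compact set surjecting onto $[U]$, and let $\xi\ge0$ have integral one. Then
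$$
\mu_\eta(C)\le(\xi*\Av^U\mu_\eta)(\on{supp}(\xi)\,\Omega\,C),
$$
which is bounded by Proposition~\ref{Pp_Euler}. Since $S$ can be enlarged at will, the same proposition gives $\xi*\Av^U\mu=m$ for any limit measure $\mu$. Let $\xi$ run through an approximate identity. \QED

\section{Equivariance of limit measures}
\label{Sect_equiv}

In this section we attach to $Y$ a normal subgroup $R\subset U$, and show that no information is lost by averaging a limit measure over $[R]$. Theorem~\ref{Thm_unip} follows, because in that case $R=U$.

\ssec{Modifications}

\begin{Def}
A \emph{modification} consists of a smooth irreducible $F$-variety $Y'$, a prime divisor $D'\subset Y'$, two \'etale maps $p_1,p_2:Y'\to Y$ and a morphism $r:Y'-D'\to U$, such that
\begin{itemize}
\item $p_1^{-1}(Y-Y^\circ)=p_2^{-1}(Y-Y^\circ)=D'$;
\item $p_1(D')$ and $p_2(D')$ lie in one and the same $D_i$;
\item $p_2(y)=r(y)\,p_1(y)$ on $Y'-D'$.
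\end{itemize}
\end{Def}

\sssec{} We may shrink $Y'$ to any neighbourhood of the generic point of $D'$. A morphism from $Y'-D'$ to an affine variety is called \emph{regular} if it extends over this generic point. Otherwise it \emph{has a pole}.

Let $R\subset U$ be the smallest normal algebraic $F$-subgroup such that $r$ is regular modulo $R$ for every modification. It exists, because $U/(R_1\cap R_2)\to U/R_1\times U/R_2$ is a closed immersion.

\begin{Lm}
\label{Lm_R}
i) One has $U_0\subset R$.

\smallskip\noindent
ii) If $T$ is trivial then $R=U$.
\end{Lm}
\begin{proof}
i) Assume the contrary. The Lie algebras of the stabilizers form a vector bundle on $Y^\circ$. It has a rational section $\vartheta$ which is nonzero modulo $\on{Lie}R$. Let $s$ be a local equation of some $D_i$. Take for $p_1=p_2$ the inclusion of a small open subset meeting $D_i$, and $r=\exp(s^{-k}\vartheta)$. For $k$ large, $r$ has a pole modulo $R$, a contradiction.

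\smallskip\noindent
ii) Otherwise there is a nonzero homomorphism $x:U/R\to\Ga$. By i) it defines a nonconstant function on $Y^\circ=U/U_0$. Since $Y$ is projective, $x$ has a pole of some order $k\ge1$ along some $D_i$.

Choose \'etale coordinates $(s,z)=(s,z_2,z_3,\ldots)$ on an open subset $V\subset Y$ meeting $D_i$, such that $V-Y^\circ=V\cap D_i=\{s=0\}$. Consider
$$
\{(y_1,y_2)\in V\times V\mid s(y_2)=2s(y_1),\;z(y_2)=z(y_1)\}.
$$
Its two projections $p_1,p_2$ are \'etale. The diagonal $D'$ of $V\cap D_i$ is a connected component of the locus $s(y_1)=0$ in it. The map $U\to U/U_0$ has a section, so a neighbourhood of $D'$ can be made into a modification. The function $x(r)=x\circ p_2-x\circ p_1$ has a pole, since its leading coefficient is that of $x\circ p_1$ multiplied by $2^{-k}-1$. This contradicts the definition of $R$.
\end{proof}

\ssec{Modifications at an auxiliary place}

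\sssec{} Let $U(\bA)$ act on $L^2(U(F)\backslash U(\bA))$ by right translations. Since the quotient is compact, this is a Hilbert sum of countably many irreducible representations.

Given a modification, shrink it so that $D'$ is smooth, is cut out by a function $s$, and its images under $p_1,p_2$ meet no component of the boundary other than $D_i$. For almost all $v$ set
$$
A'_v=\{y\in Y'(\cO_v)\mid v(s(y))=1\},
$$
equipped with the canonical measure. Let $\Sigma$ be the set of large places which split completely in the field of constants of $D'$. For $v\in\Sigma$ one has $\on{vol}(A'_v)\gg q_v^{-1}$, whence
\begin{equation}
\label{diverge}
\sum_{v\in\Sigma}\on{vol}(A'_v)=\infty .
\end{equation}

\begin{Lm}
\label{Lm_gap}
Let $\Pi\subset L^2(U(F)\backslash U(\bA))$ be an irreducible subrepresentation on which $R(\bA)$ acts nontrivially. There are a modification and $\delta>0$ such that, for almost all $v\in\Sigma$ and all $U(\cO_v)$-invariant $\phi\in\Pi$,
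$$
\int_{A'_v}\|r(y)\phi-\phi\|^2dy\ge\delta\,\on{vol}(A'_v)\,\|\phi\|^2 .
$$
\end{Lm}
\begin{proof}
{\bf Step 1.} Let $\bar U$ be the quotient of $U$ by the largest normal algebraic $F$-subgroup whose adelic points act trivially on $\Pi$. Let $Z$ be the center of $\bar U$. Then $Z(\bA)$ acts on $\Pi$ by a character trivial on $Z(F)$. This character is $\psi\circ\ell$ for a homomorphism $\ell:Z\to\Ga$. By maximality $\ell$ is injective, and we use it to identify $Z$ with $\Ga$.

The image of $R$ in $\bar U$ is nontrivial. So there is a modification for which the image $\bar r$ of $r$ in $\bar U$ has a pole.

\medskip\noindent
{\bf Step 2.} Let $\cO$ be the local ring of $Y'$ at the generic point of $D'$, and $\cK$ its fraction field. The subgroup $\Gamma\subset\bar U(\cK)$ generated by $\bar U(\cO)$ and $\bar r$ is nilpotent and strictly contains $\bar U(\cO)$. Hence some $g\in\Gamma-\bar U(\cO)$ normalizes $\bar U(\cO)$.

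Then $\on{Ad}g$ is an automorphism of the lattice $\on{Lie}\bar U\otimes\cO$. The adjoint representation of $\bar U/Z$ is a closed immersion, so $g\in Z(\cK)\bar U(\cO)$. Thus $\Gamma$ contains an element $z\in Z(\cK)=\cK$ with a pole.

Write $z$ as a word in $\bar r^{\pm1}$ and elements of $\bar U(\cO)$. Shrink $Y'$ so that these elements are defined on $Y'$, and $z=c\,s^{-k}$ with $c$ invertible and $k\ge1$. For almost all $v$ the elements in question map $Y'(\cO_v)$ to $\bar U(\cO_v)$, which fixes $\phi$. If $C$ is the length of the word, we get for $y\in A'_v$
$$
|\psi_v(z(y))-1|\cdot\|\phi\|\le C\,\|r(y)\phi-\phi\| .
$$

\medskip\noindent
{\bf Step 3.} Consider a residue class meeting $A'_v$, with $v\nmid k$. Complete $s$ to a system of coordinates on it, and fix the other coordinates. After a measure preserving change of the variable $s$, one has $z=c_0s^{-k}$ with $c_0\in\cO_v^*$.

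If $k=1$, the mean of $\psi_v(z)$ over $v(s)=1$ is $-1/(q_v-1)$. If $k\ge2$, it is zero, because each coset of $1+\varpi_v\cO_v$ is mapped uniformly onto a coset of $\varpi_v^{1-k}\cO_v$. So the mean of $|\psi_v(z)-1|^2$ over $A'_v$ is at least $2$. Take $\delta=2/C^2$.
\end{proof}

\sssec{}
\label{Sect_expectation}
Up to a scalar, $\tau$ is the product of the probability measures proportional to the $\tau_v$. Let $\Phi$ be a bounded Borel map from $\cZ$ to a separable Hilbert space. For $w\in Y(F_S)\times N$ write $\Phi_S(w)$ for the mean of $\Phi(w,\cdot)$ over $\prod_{v\notin S}Y(F_v)$. For $v\notin S$ and $y\in Y(F_v)$ write $\Phi_{S,v}(w,y)$ for the mean with the $v$-component equal to $y$.

The functions $\Phi_{S,v}(w,\cdot)-\Phi_S(w)$ are the projections of $\Phi(w,\cdot)$ to pairwise orthogonal subspaces. Bessel's inequality gives
\begin{equation}
\label{Bessel}
\sum_{v\notin S}\int_{Y(F_v)}\|\Phi_{S,v}(w,y)-\Phi_S(w)\|^2d\tau_v(y)<\infty .
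\end{equation}
If $\Phi_S=0$ almost everywhere for all large $S$, then $\Phi=0$ almost everywhere.

\begin{Pp}
\label{Pp_ergodic}
Any $U(F)$-invariant element $f\in L^\infty(\cZ,m)$ is invariant under $R(\bA)$.
\end{Pp}
\begin{proof}
Since $U(F)$ is countable, we may represent $f$ by a bounded Borel function which is invariant everywhere. For $z\in\cZ$ the function $u\mapsto f(uz)$ lies in $L^2(U(F)\backslash U(\bA))$. Let $\Pi$ be as in Lemma~\ref{Lm_gap}, and let $\Phi(z)$ be the projection of this function to $\Pi$. Then $\Phi(gz)=g\Phi(z)$ for all $g\in U(\bA)$ and $z\in\cZ$. It suffices to show that $\Phi=0$ almost everywhere for each such $\Pi$. Indeed, for almost all $z$ the function $u\mapsto f(uz)$ is then invariant under the normal subgroup $R(\bA)$.

Take the modification given by Lemma~\ref{Lm_gap}. Fix $S$ and $w$, and set $\phi=\Phi_S(w)$, $\phi_v=\Phi_{S,v}(w,\cdot)$. For $v\notin S$ the group $U(\cO_v)$ preserves $\tau_v$ and $c_v$ vanishes on it. So it fixes $\phi$.

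Let $v\in\Sigma$ be large and $y\in A'_v$. Both $p_1(y)$ and $p_2(y)$ meet $D_i$ with multiplicity one and meet no other component of the boundary. So $h_v$ takes the same value at them, and $c_v(r(y),p_1(y))=0$ by (\ref{cocycle}). This gives $\phi_v(p_2(y))=r(y)\phi_v(p_1(y))$, and therefore
$$
\|r(y)\phi-\phi\|\le\|\phi_v(p_1(y))-\phi\|+\|\phi_v(p_2(y))-\phi\| .
$$
Since $p_1,p_2$ are \'etale, the direct images of the measure on $A'_v$ are bounded by a multiple of $\tau_v$ independent of $v$. By (\ref{Bessel}),
$$
\sum_{v\in\Sigma-S}\int_{A'_v}\|r(y)\phi-\phi\|^2dy<\infty .
$$
Lemma~\ref{Lm_gap} and (\ref{diverge}) now force $\phi=0$.
\end{proof}

\begin{Pp}
\label{Pp_rigid}
Let $V\subset R$ be an algebraic $F$-subgroup, normal in $U$. If a $U(F)$-invariant positive measure $\mu$ on $\cZ$ satisfies $\Av^V\mu=m$, then $\mu=m$.
\end{Pp}
\begin{proof}
We argue by induction on $\dim V$. If $V\ne1$, there is a surjective homomorphism $x:V\to\Ga$ invariant under conjugation by $U$. Let $V'$ be its kernel. For $a\in F$ set
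$$
\mu^a=\int_{[V]}\psi(a\,x(u))\;u\mu\,du .
$$
This complex measure is $U(F)$-invariant, and $|\mu^a|\le\Av^V\mu=m$. So it has a bounded $U(F)$-invariant density with respect to $m$. By Proposition~\ref{Pp_ergodic}, $\mu^a$ is $V(\bA)$-invariant. On the other hand, $g\mu^a=\psi(-a\,x(g))\mu^a$ for $g\in V(\bA)$. So $\mu^a=0$ for $a\ne0$.

The $\mu^a$ are the Fourier coefficients of the continuous measure-valued function $u\mapsto u\Av^{V'}\mu$ on $V(\bA)/V'(\bA)V(F)=\bA/F$. This function is therefore constant, and $\Av^{V'}\mu=m$.
\end{proof}

\sssec{Proof of Theorem~\ref{Thm_unip}} By Lemma~\ref{Lm_R}, $R=U$. By Propositions~\ref{Pp_average} and \ref{Pp_rigid}, every limit measure equals $m$. Apply Lemma~\ref{Lm_reduction}. \QED

\begin{Rem}
\label{Rem_example}
The same proof gives (\ref{MP}) in the situation of Theorem~\ref{Thm_solv} whenever $R=U$. This condition may fail. Let the group $ax+b$ act diagonally on $\PP^1\times\PP^1$. At the generic point of each boundary component one of the two coordinates is finite. So $r$ is always regular, and $R=1$. This is the basic example of a root of type T.
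\end{Rem}

\section{Spherical varieties}
\label{Sect_sph}

In this section we prove Theorem~\ref{Thm_sph}. The simple roots which are not of type T are handled by Proposition~\ref{Pp_rigid}, and the remaining ones by Hecke operators.

\ssec{Simple roots and divisors}

\sssec{} Write $B_G=U\rtimes T_G$. Section~\ref{Sect_limit} provides a subtorus $T\subset T_G$, the group $B=U\rtimes T$ and an action of $G(\bA)$ on $\cZ$. The $D_i$ are the $B_G$-stable prime divisors. Restriction to $T$ identifies the lattice $\Lambda$ of weights of rational $B_G$-eigenfunctions with $X^*(T)$. We take $\chi_\alpha=\alpha^{-1}\circ\gq$, so that $\ord_{D_i}\chi_\alpha=-\la\alpha,n_i\ra$.

\sssec{}
\label{Sect_types}
We recall some facts from \cite{Kn}, \cite{Lu}, see also (\cite{Ti}, Section~30). For a simple root $\alpha$ set $Y_\alpha=P_\alpha Y^\circ$, which is open in $Y$. Its quotient by the radical of $P_\alpha$ is, over $\bar F$, a spherical variety $\PGL_2/H_\alpha$. Here $H_\alpha$ is not the normalizer of a torus, for then the stabilizer of $y_0$ in $B_G$ would surject onto $\ZZ/2\ZZ$. Let $P_\alpha$ act on $\PP^1$ so that $B_G$ fixes $\infty$. Then $U$ acts by translations, through a homomorphism $x_\alpha:U\to\Ga$. Three cases remain.
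\begin{itemize}
\item \emph{Type G}: $H_\alpha=\PGL_2$. Then $Y_\alpha=Y^\circ$, and $\alpha^\vee$ vanishes on $\Lambda$.
\item \emph{Type U}: $H_\alpha$ lies between a Borel subgroup and its unipotent radical. There is a unique equivariant map $x:Y_\alpha\to\PP^1$, and $Y^\circ=\{x\ne\infty\}$. The closure $D_\alpha$ of $x^{-1}(\infty)$ is $P_\beta$-stable for every $\beta$ of type T, and $\ord_{D_\alpha}\chi_\beta=\la\beta,\alpha^\vee\ra$.
\item \emph{Type T}: $H_\alpha$ is a torus. This happens exactly when $\alpha$ is a spherical root. Over $\bar F$ there are two equivariant maps $x:Y_\alpha\to\PP^1$. They differ at every point, and $Y^\circ$ is the locus where both are finite. The function $\chi_\alpha$ has a simple zero along each of the two divisors $x^{-1}(\infty)$.
\end{itemize}
For a set $J$ of simple roots write $R_J$ for the unipotent radical of $P_J$. Let $J_0$ be the set of roots of type T.

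\begin{Lm}
\label{Lm_divisors}
i) Condition $(*)$ holds if $Y$ is toroidal or if $G$ has semisimple rank one.

\smallskip\noindent
ii) Under $(*)$, its conclusion holds for every nonempty union $J$ of connected components of $J_0$.
\end{Lm}
\begin{proof}
i) If $Y$ is toroidal, the valuations of the $G$-stable divisors generate the valuation cone, which spans $\Hom(\Lambda,\QQ)$. So one of them is nonzero on $\alpha$. In semisimple rank one $\chi_\alpha$ is regular on the dense $G$-orbit, so its poles are $G$-stable.

\smallskip\noindent
ii) We may assume that some $\alpha\in J$ is adjacent to a simple root $\beta\notin J$. Then $\beta\notin J_0$, and $\beta$ is not of type G because $\la\alpha,\beta^\vee\ra\ne0$. The divisor $D_\beta$ has the desired properties.
\end{proof}

\begin{Lm}
\label{Lm_RJ}
One has $R_{J_0}\subset R$.
\end{Lm}
\begin{proof}
If $(p_1,p_2,r)$ is a modification and $t\in T_G(F)$, then so is $(tp_1,tp_2,trt^{-1})$. Hence $R$ is normal in $B_G$. Now $R_{J_0}$ is the smallest normal subgroup of $U$ containing the root subgroups of the simple roots $\alpha\notin J_0$. So it suffices to show that $x_\alpha$ is nonzero on $R$ for these $\alpha$.

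If $\alpha$ is of type G, the stabilizer of $y_0$ in $P_\alpha$ surjects onto $\PGL_2$. Lifting a unipotent element, we see that $x_\alpha$ is nonzero on $U_0$, and $U_0\subset R$ by Lemma~\ref{Lm_R}.

Let $\alpha$ be of type U, and let $\SL_2$ act through its root homomorphism to $P_\alpha$. Write $u(a)$ and $u^-(a)$ for the upper and lower unipotent matrices with off-diagonal entry $a$. The matrix
$$
g(x)=u(2x)\,u^-\Big(\frac1{2x}\Big)\,u(-x)=\begin{pmatrix}2&0\\1/(2x)&1/2\end{pmatrix}
$$
is regular on $\PP^1-\{0\}$ and sends $x$ to $2x$. So $\theta(y)=g(x(y))\,y$ is an automorphism of $Y'=\{x\ne0\}\subset Y_\alpha$ preserving $D'=x^{-1}(\infty)$.

Let $y\in Y'-D'$. The point $u(-x(y))y$ lies over $0\in\PP^1$. So its orbit under the unipotent radical of $P_\alpha$ is preserved by all $u^-(a)$. This shows that $\theta(y)\in Uy$. The action map $U\times Y^\circ\to Y^\circ\times_TY^\circ$ has a section, so we obtain a modification with $p_1=\on{id}$, $p_2=\theta$. For it $x_\alpha(r)=x\circ\theta-x=x$ has a pole.
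\end{proof}

\ssec{Invariance under $G(F)$}

\begin{Lm}
\label{Lm_GF}
Every limit measure $\mu=\lim\mu_{\eta_k}$ is $G(F)$-invariant.
\end{Lm}
\begin{proof}
It is invariant under $B_G(F)$. So it suffices to treat a representative $s\in P_\alpha(F)$ of a simple reflection. Set $W=Y^\circ-sY^\circ$. Then $sY^\circ-Y^\circ=sW$. It is thus enough to prove that the contribution of $W(F)$ to $\mu_{\eta_k}$ tends to zero.

The set $W$ is the locus in $Y^\circ$ where one of the maps $x$ of Section~\ref{Sect_types} vanishes. If there are two of them and they are exchanged by the Galois group, then $W(F)$ is empty, since they have no common zero. So consider a map $x$ defined over $F$, and let $W_x$ be the closure of $x^{-1}(0)$ in $Y$. It is disjoint from $x^{-1}(\infty)$, which is $U$-stable and geometrically irreducible of codimension one.

Let $\mathcal E\subset Y(\bA)$ be the set of points whose reduction lies in $x^{-1}(\infty)$ at only finitely many places. It is $U(\bA)$-invariant and contains $W_x(\bA)$. The reduction at $v$ lies in $x^{-1}(\infty)$ with probability $\gg q_v^{-1}$, so $\tau(\mathcal E)=0$ by the Borel--Cantelli lemma. By Proposition~\ref{Pp_average},
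$$
\mu(\mathcal E\times N)=\Av^U\mu(\mathcal E\times N)=0 .
$$
For a compact $C\subset N$ the set $W_x(\bA)\times C$ is compact. Therefore its mass for $\mu_{\eta_k}$ tends to zero.
\end{proof}

\ssec{Hecke operators}

\sssec{} Let $J\subset J_0$, let $M$ be the standard Levi subgroup of $P_J$, and $U_M=U\cap M$. Let $J_1$ be a connected component of $J$, and $L\to M$ the simply connected cover of the corresponding simple factor.

\begin{Pp}
\label{Pp_Hecke}
Assume that some $D_i$ has a $P_J$-stable geometric component $D$, and $\la\alpha,n_i\ra\ne0$ for some $\alpha\in J_1$. Then for any limit measure $\mu$, the measure $\mu_J=\Av^{R_J}\mu$ is $L(\bA)$-invariant.
\end{Pp}
\begin{proof}
{\bf Step 1.} Consider the homogeneous spherical $M$-variety $Y_M=P_JY^\circ/R_J$. Its dense Borel orbit is $Y^\circ/R_J$, and all the simple roots of $M$ are of type T for it. The restriction of $\ord_D$ to $\bar F(Y_M)$ is an $M$-invariant valuation. Spherical roots are nonpositive on invariant valuations, so $\la\alpha,n_i\ra\ge0$ for all $\alpha\in J$.

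No root is of type G for $Y_M$. So the local structure theorem (\cite{BLV}; \cite{Ti}, Section~29) gives a point $y_1\in Y^\circ(\bar F)$ with two properties. Its orbit map is an isomorphism $U_M\times T\to Y^\circ/R_J$, and every $M$-invariant valuation is nonnegative on the regular functions on the factor $U_M$.

Let $\Sigma$ be the set of large places which split completely in a finite extension of $F$ over which $y_1$ and $D$ are defined. For $v\in\Sigma$ embed this extension in $F_v$, and set $a=n_i(\varpi_v)$. Let $A_v\subset Y(\cO_v)$ be the set of points which meet a fixed small dense open subset of $D$ with multiplicity one. By the above,
\begin{equation}
\label{A_v}
A_v\subset B(\cO_v)\,R_J(F_v)\,a\,y_1,\qquad\tau_v(A_v)\gg q_v^{-1}.
\end{equation}

\medskip\noindent
{\bf Step 2.} By Lemma~\ref{Lm_GF} and Proposition~\ref{Pp_average}, $\mu_J$ is invariant under $M(F)R_J(\bA)$, and $\Av^{U_M}\mu_J=m$. For $\phi\in C_c([M])$ set
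$$
\mu^\phi=\int_{[M]}\phi(g)\;g\mu_J\,dg .
$$
This measure is $R_J(\bA)$-invariant, and $g\mu^\phi=\mu^{g\phi}$ for $g\in M(\bA)$.

By reduction theory, $[M]$ is covered by a Siegel set $K\cdot T^+\cdot[U_M]$. Here $K$ is a maximal compact subgroup, and $T^+\subset[T_G]$ is given by upper bounds on $|\alpha(t)|$, $\alpha\in J$. Let $\delta_M$ be the absolute value of the product of the positive roots of $M$, and put
$$
\|\phi\|_\gS=\int_K\int_{T^+}\sup_u|\phi(ktu)|\;\delta_M(t)\,dt\,dk .
$$
Since $m$ is $M(\bA)$-invariant, $|\mu^\phi|\le\|\phi\|_\gS\,m$ for a suitable normalization of Haar measures. So
\begin{equation}
\label{density}
\mu^\phi=f^\phi m,\qquad\|f^\phi\|_\infty\le\|\phi\|_\gS .
\end{equation}

Call a \emph{slab} the preimage of a compact set under the natural map $[M]\to\Hom(X^*(M),\RR)$. The indicator of a slab has finite norm. The norm is invariant under the archimedean center of $M$, which surjects onto $\Hom(X^*(M),\RR)$. Hence $\|g\phi\|_\gS$ is bounded independently of $g\in M(\bA)$.

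\medskip\noindent
{\bf Step 3.} Take $\phi=\phi_0-l\phi_0$, where $\phi_0\in C_c([M])$ is smooth and $l\in L(\bA)$. Let $S$ be so large that $\phi$ is $M(\cO_v)$-invariant for $v\notin S$. For $v\in\Sigma-S$ consider its Hecke transform
$$
\phi^{(v)}=\int_{M(\cO_v)}ka^{-1}\phi\;dk .
$$
We claim that $\|\phi^{(v)}\|_\gS\to0$ as $q_v\to\infty$. Averaging over $L(\cO_v)$ only, one gets
$$
\|\phi^{(v)}\|_{L^2}^2\le\int_{L(\cO_v)}\la aka^{-1}\phi,\phi\ra\,dk .
$$
The cocharacter $n_i$ does not centralize $L$. So the $k$ with $aka^{-1}\in L(\cO_v)$ reduce into a proper parabolic subgroup, and have measure $O(q_v^{-1})$. For the other $k$ the element $aka^{-1}$ leaves every compact subset of $L(\bA)$ as $q_v\to\infty$. By Lemma~\ref{Lm_mixing}, $\phi^{(v)}\to0$ in $L^2$.

Translate the $\phi^{(v)}$ by elements of the archimedean center so that they are supported in a single slab. They are uniformly bounded, invariant under a fixed compact open subgroup of the finite adelic points, and uniformly Lipschitz at the archimedean places. So they tend to zero uniformly on compact sets. Our claim follows by dominated convergence.

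\medskip\noindent
{\bf Step 4.} Use the notation of Section~\ref{Sect_expectation}. Let $\phi'$ be a linear combination of $M(F_v)$-translates of $\phi$. Then $f^{\phi'}$ is invariant under an open subgroup of $B(\cO_v)$, whose orbits in $Y^\circ(F_v)$ are open. So for every $y\in Y^\circ(F_v)$ we have a well-defined element
$$
f^{\phi'}[y]=(f^{\phi'})_{S,v}(\cdot,y)\in L^\infty(Y(F_S)\times N).
$$
If $g\in M(F_v)$ and $y,gy\in Y^\circ(F_v)$, then $f^{g\phi'}[gy]$ is the translate of $f^{\phi'}[y]$ by $c_v(g,y)\in N$. Similarly, the action of $R_J(F_v)$ on $y$ only translates $f^{\phi'}[y]$.

Set $\phi_1=a^{-1}\phi$. By (\ref{A_v}), for all $y\in A_v$,
$$
\|f^\phi[y]\|_\infty=\|f^\phi[ay_1]\|_\infty=\|f^{\phi_1}[y_1]\|_\infty .
$$
Since $n_i$ is dominant for $M$, the function $\phi_1$ is invariant under $U_M(\cO_v)T(\cO_v)$. So $f^{\phi_1}[y]$ is independent of $y\in B(\cO_v)y_1=Y^\circ(\cO_v)$. One has $k^{-1}y_1\in Y^\circ(\cO_v)$ for all $k\in M(\cO_v)$ outside a set of measure $O(q_v^{-1})$. For such $k$,
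$$
f^{k\phi_1}[y_1]=f^{\phi_1}[k^{-1}y_1]=f^{\phi_1}[y_1].
$$
Integrating over $k$ and using Step~2, we obtain
$$
\|f^{\phi_1}[y_1]\|_\infty\le\|\phi^{(v)}\|_\gS+O(q_v^{-1}).
$$

By Step~3, $(f^\phi)_{S,v}$ tends to zero uniformly on $A_v$. Since $\sum_{v\in\Sigma}\tau_v(A_v)=\infty$, the inequality (\ref{Bessel}) forces $(f^\phi)_S=0$. This holds for all large $S$, so $\mu^\phi=0$. Thus $\mu^{\phi_0}$ is $L(\bA)$-invariant for every $\phi_0$. Let $\phi_0$ tend to the delta-function at the unit.
\end{proof}

\sssec{Proof of Theorem~\ref{Thm_sph}} Let $\mu$ be a limit measure. We show by induction that $\mu_J=m$ for every union $J$ of connected components of $J_0$. For $J=\emptyset$ this is Proposition~\ref{Pp_average}.

Let $J\ne\emptyset$. By Lemma~\ref{Lm_divisors} ii) and Proposition~\ref{Pp_Hecke}, $\mu_J$ is invariant under $L(\bA)$ for some component $J_1\subset J$. Averaging it over the maximal unipotent subgroup of $L$, we get $\mu_J=\mu_{J-J_1}=m$.

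In particular, $\Av^{R_{J_0}}\mu=m$. By Lemma~\ref{Lm_RJ} and Proposition~\ref{Pp_rigid}, $\mu=m$. It remains to apply Lemma~\ref{Lm_reduction}. \QED

\appendix

\section{Generalities}

\ssec{Equidistribution of ideals}

\sssec{} Let $E$ be a finite extension of $F$. Let $C$ be the quotient of its idele class group by the local units at the places not above $S$. Give $C$ the Haar measure whose direct image under $-\log|\cdot|$ is the Lebesgue measure. An ideal $\ga$ prime to $S$ defines an element of $C$ with $|\ga|=(\Nm\ga)^{-1}$. Set
$$
\sigma=\sum_\ga(\Nm\ga)^{-1}\delta_\ga,
$$
the sum being over the integral ideals prime to $S$. Let $\lambda_E$ be the residue at $1$ of the zeta function of $E$ with the factors above $S$ removed.

\begin{Lm}
\label{Lm_ideals}
For $f\in C_c(C)$ the integral $\int f(c^{-1}x)\,d\sigma(x)$ is a bounded function of $c\in C$. It tends to $\lambda_E\int_Cf$ as $|c|\to0$.
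\end{Lm}
\begin{proof}
Write $C=C^1\times\RR$ with $C^1$ compact. For a nontrivial character $\chi$ of $C^1$, the Hecke $L$-function of $\chi$ is entire. The Ikehara theorem gives
$$
\sum_{\Nm\ga\le X}1\sim\lambda_EX,\qquad\sum_{\Nm\ga\le X}\chi(\ga)=o(X),
$$
see (\cite{La}, Chapter~XV). Apply partial summation and Weyl's criterion.
\end{proof}

\ssec{Mixing}

\sssec{} Let $L$ be a split simple simply connected group. The adelic mixing theorem \cite{GMO} says that the matrix coefficients of $L(\bA)$ on the functions of mean zero in $L^2([L])$ vanish at infinity. We need the following consequence.

\begin{Lm}
\label{Lm_mixing}
Let $L\to M$ be the simply connected cover of a simple factor of a split reductive group. Let $\phi=\phi_0-l_0\phi_0$ with $\phi_0\in C_c([M])$, $l_0\in L(\bA)$. Then $\la l\phi,\phi\ra\to0$ as $l\to\infty$ in $L(\bA)$.
\end{Lm}
\begin{proof}
The group $M$ acts on $L$ by conjugation. For $g\in M(\bA)$ the function $\phi^g(l')=\phi(gl')$ on $[L]$ has mean zero. Disintegrating the invariant measure on $[M]$ along the orbits of $L(\bA)$, one gets
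$$
\la l\phi,\phi\ra=\int_{[M]}\la(g^{-1}lg)\phi^g,\phi^g\ra_{L^2([L])}\,dg .
$$
The integrand tends to zero for each $g$, and is bounded by the integrable function $\|\phi^g\|^2$.
\end{proof}

\begin{thebibliography}{BBDG}

\bibitem[BT]{BT} V.~Batyrev, Yu.~Tschinkel, Manin's conjecture for toric varieties, J. Algebraic Geom. 7 (1998).

\bibitem[BBDG]{BBDG} V.~Blomer, J.~Br\"udern, U.~Derenthal, G.~Gagliardi, The Manin--Peyre conjecture for smooth spherical Fano varieties of semisimple rank one, Forum Math. Sigma 12 (2024).

\bibitem[BHM]{BHM} C.~Boyer, J.~Hurtubise, R.~J.~Milgram, Stability theorems for spaces of rational curves, Internat. J. Math. 12 (2001).

\bibitem[BLV]{BLV} M.~Brion, D.~Luna, Th.~Vust, Espaces homog\`enes sph\'eriques, Invent. Math. 84 (1986).

\bibitem[CLT]{CLT} A.~Chambert-Loir, Yu.~Tschinkel, On the distribution of points of bounded height on equivariant compactifications of vector groups, Invent. Math. 148 (2002).

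\bibitem[COU]{COU} L.~Clozel, H.~Oh, E.~Ullmo, Hecke operators and equidistribution of Hecke points, Invent. Math. 144 (2001).

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, La descente sur les vari\'et\'es rationnelles, II, Duke Math. J. 54 (1987).

\bibitem[DL]{DL} G.~Dhillon, S.~Lysenko, Semi-infinite parabolic IC-sheaf II: the Ran space version, arXiv preprint (2025).

\bibitem[El]{El} P.~D.~T.~A.~Elliott, Probabilistic number theory I, Springer (1979).

\bibitem[FMT]{FMT} J.~Franke, Yu.~Manin, Yu.~Tschinkel, Rational points of bounded height on Fano varieties, Invent. Math. 95 (1989).

\bibitem[Fu]{Fu} H.~Furstenberg, Strict ergodicity and transformation of the torus, Amer. J. Math. 83 (1961).

\bibitem[GMO]{GMO} A.~Gorodnik, F.~Maucourant, H.~Oh, Manin's and Peyre's conjectures on rational points and adelic mixing, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[GO]{GO} A.~Gorodnik, H.~Oh, Rational points on homogeneous varieties and equidistribution of adelic periods, Geom. Funct. Anal. 21 (2011).

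\bibitem[Kn]{Kn} F.~Knop, On the set of orbits for a Borel subgroup, Comment. Math. Helv. 70 (1995).

\bibitem[La]{La} S.~Lang, Algebraic number theory, 2nd ed., Springer (1994).

\bibitem[LR]{LR} C.~Le Rudulier, Points alg\'ebriques de hauteur born\'ee sur une surface, Bull. Soc. Math. France 147 (2019).

\bibitem[Lu]{Lu} D.~Luna, Grosses cellules pour les vari\'et\'es sph\'eriques, in: Algebraic groups and Lie groups, Cambridge Univ. Press (1997).

\bibitem[Ne]{Ne} S.~Neshveyev, Ergodicity of the action of the positive rationals on the group of finite adeles and the Bost--Connes phase transition theorem, Proc. Amer. Math. Soc. 130 (2002).

\bibitem[Pe1]{Pe1} E.~Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, Duke Math. J. 79 (1995).

\bibitem[Pe2]{Pe2} E.~Peyre, Beyond heights: slopes and distribution of rational points, in: Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276 (2021).

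\bibitem[SW]{SW} Y.~Sakellaridis, J.~Wang, Intersection complexes and unramified $L$-factors, J. Amer. Math. Soc. 35 (2022).

\bibitem[STT]{STT} J.~Shalika, R.~Takloo-Bighash, Yu.~Tschinkel, Rational points on compactifications of semi-simple groups, J. Amer. Math. Soc. 20 (2007).

\bibitem[ST]{ST} J.~Shalika, Yu.~Tschinkel, Height zeta functions of equivariant compactifications of unipotent groups, Comm. Pure Appl. Math. 69 (2016).

\bibitem[StT]{StT} M.~Strauch, Yu.~Tschinkel, Height zeta functions of toric bundles over flag varieties, Selecta Math. 5 (1999).

\bibitem[TT]{TT} S.~Tanimoto, Yu.~Tschinkel, Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups, Contemp. Math. 566 (2012).

\bibitem[Ti]{Ti} D.~Timashev, Homogeneous spaces and equivariant embeddings, Springer (2011).

\bibitem[Wa]{Wa} V.~Y.~Wang, Asymptotic growth of translation-dilation orbits, arXiv preprint (2023).

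\bibitem[We]{We} A.~Weil, Adeles and algebraic groups, Birkh\"auser (1982).

\end{thebibliography}

\end{document}
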